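\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conj*}{Conjecture}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}

\title[Motivated cycles and poles of $L$-functions]{Motivated cycles and poles of $L$-functions of $\SO(n,2)\times\GL(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a pole of a Rankin--Selberg $L$-function of $\SO(n,2)\times\GL(2)$, with matching Hodge types, gives a motivated cycle on the product of an orthogonal Shimura variety and a Kuga--Sato variety. This holds for every $n\geq3$, with no genericity assumption. Granting Arthur's classification, we deduce that in degrees below $2n/3$ the Andr\'e motive of the Shimura variety is a sum of Artin--Tate motives and twisted motives of elliptic newforms.
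\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a smooth projective variety $Z$ over $\Q$, algebraic cycles, Galois invariants and poles of $L$-functions are expected to be related as follows.

\begin{conj*}(Tate) The Galois invariants of $H^{2c}(Z_{\Qb},\Q_\ell(c))$ are spanned by cycles of codimension $c$. Their dimension is the order of the pole of $L(s,H^{2c}(Z))$ at $s=c+1$.
\end{conj*}

Lemma \cite{Le} studied the product of a Siegel threefold and a modular curve. For a globally generic representation of $\mathrm{GSp}(4)$, he showed that a pole of the degree eight $L$-function forces an embedded product of modular curves to have a non-zero class. Sweeting \cite{Sw} then proved that this cycle is invisible to the other members of the packet, which carry Tate classes too.

We construct the predicted classes as \emph{motivated cycles} in the sense of Andr\'e \cite{An}, on orthogonal Shimura varieties of every dimension. Motivated cycles are obtained from algebraic cycles by adjoining the inverses of the hard Lefschetz isomorphisms. They are absolute Hodge classes, and they are algebraic if the standard conjecture of Lefschetz type holds. In this paper a \emph{motive} is an Andr\'e motive over $\Q$ with coefficients in $\Qb\subset\C$.

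Let $V$ be a quadratic space over $\Q$ of signature $(n,2)$, with $n\geq3$, and put $G=\SO(V)$. Let $X_K$ be the Shimura variety of $G$ of neat level $K$. It is defined over $\Q$ and has dimension $n$. Let $\overline X_K$ be a smooth projective toroidal compactification over $\Q$, and put
$$
h^i(X_K)=\mathrm{Im}\big(H^i(\overline X_K)\to H^i(X_K)\big),\qquad h^i(X)=\varinjlim_K h^i(X_K).
$$
Consider integers $p,q\geq0$ with $p>n/2$ and $i=p+q\leq n$. Exactly one irreducible unitary representation $A^{p,q}$ of $G(\R)$ has a primitive cohomology class of type $(p,q)$. It is a discrete series if $i=n$. To a cuspidal representation $\Pi=A^{p,q}\otimes\Pi_f$ we attach the motive
$$
M(\Pi_f)=\Hom_{G(\A_f)}(\Pi_f,h^i(X)).
$$
For a newform $g$ of weight at least two, $\pi_g$ denotes its unitary cuspidal representation and $M(g)$ its rank two motive, cut out of a Kuga--Sato variety by Scholl \cite{Sc}.

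\begin{thm}\label{main1}
Let $\Pi$ be a cuspidal representation of $G(\A)$ with $\Pi_\infty\simeq A^{p,q}$. Let $g$ be a newform of weight $p-q+1$ with $\pi_g$ self-dual. Assume that $L^S(s,\Pi\times\pi_g)$ has a pole at $s=1+(n-i)/2$ for every sufficiently large finite set of places $S$. Then $M(g)(-q)$ is a direct summand of $M(\Pi_f)$.
\end{thm}

This theorem is unconditional and does not use the trace formula. In low degrees the pole is supplied by Arthur's classification \cite{Ar}, in the form (A) stated in section \ref{proofs}. Call a motive \emph{modular} if it is a direct sum of Tate twists of motives $M(g)$.

\begin{thm}\label{main2}
Assume (A) for $V$ and, if $n$ is even, for its hyperplanes of signature $(n-1,2)$. If $i<2n/3$ or $i>4n/3$, then $H^i(\overline X_K)$ is the direct sum of an Artin--Tate motive and a modular motive.
\end{thm}

Statement (A) is a theorem of Ta\"ibi \cite{Ta} when $G$ is quasi-split at every prime. So the hypothesis holds if $n$ is odd and $G$ is split at every prime. The weighted fundamental lemma underlying Arthur's work is treated in \cite{HD}.

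\begin{cor}\label{cor1}
Keep the assumption of Thm. \ref{main2}. Let $Z$ be a smooth projective curve over $\Q$, or a second variety as in Thm. \ref{main2}, of dimension at least $n$. For $c<n/3$ and every $\ell$, the $\mathrm{Gal}(\Qb/\Q)$-invariants of $H^{2c}((\overline X_K\times Z)_{\Qb},\Q_\ell(c))$ are spanned by motivated cycles.
\end{cor}

For split $V$ with $n=3$ we have $G=\mathrm{PGSp}(4)$, and we return to the setting of \cite{Le}.

\begin{cor}\label{cor2}
Let $g_4$ and $g_2$ be newforms of weights $4$ and $2$ with trivial character, and let $\Pi$ be any cuspidal member of their endoscopic packet on $\mathrm{PGSp}(4)$. Then $M(\Pi_f)\simeq M(g_4)$ if $\Pi_\infty$ is holomorphic, and $M(\Pi_f)\simeq M(g_2)(-1)$ otherwise.
\end{cor}

We do not prove that our cycles are algebraic, so Tate's conjecture itself remains open in these cases. The closest earlier result is Sweeting's. For the factor $g_2$ she constructs a Galois invariant Hodge class, also over totally real fields and for certain coefficient systems. She does not obtain an absolute Hodge class, and she leaves the factor $g_4$ as a question. In Thm. \ref{main2}, the classes of type $(r,r)$ are accounted for by Bergeron, Li, Millson and Moeglin \cite{BLMM}, whose theorem we use. What is new is the identification of the rest of the motive. For examples of holomorphic forms of non-top degree on these varieties, see Horinaga and Ma \cite{HM}.

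Like Ichino and Prasanna \cite{IP} and Sweeting, we restrict a non-tempered class from a larger Shimura variety. Here the larger variety has signature $(n+1,2)$, and the class is a residue of an Eisenstein series. The Kuga--Sato variety appears in the toroidal boundary. We show that the residual class is determined by its restriction to the boundary, and that the pole makes its restriction to $X_K$ non-zero.

Section \ref{motives} identifies the motive of a residual class. Section \ref{zeta} proves that its restriction does not vanish. Section \ref{proofs} deduces the results above.

\section{Motives for $\SO(n,2)\times\GL(2)$}\label{motives}

\subsection{Cohomology of Shimura varieties}

The category of motives is semisimple \cite{An}, so every motive is the sum of its isotypic components. By an element of a motive we mean an element of its complex Betti realization. The kernel of $H^i(\overline X_K)\to H^i(X_K)$ is a sum of images of Gysin maps. Hence $h^i(X_K)=W_iH^i(X_K)$ is a motive. Morphisms of Shimura varieties and Hecke correspondences act on it by morphisms of motives.

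Let $K_\infty=\SO(n)\times\SO(2)$ and let $\fg=\mathfrak k\oplus\fp$ be the complexified Cartan decomposition. Let $L$ be the invariant K\"ahler form representing the ample class of the Baily--Borel compactification $X_K^*$. The space of square integrable harmonic $i$-forms is
$$
\mathcal H^i(X_K)=\bigoplus_\Pi\Hom_{K_\infty}(\textstyle\bigwedge^i\fp,\Pi_\infty)\otimes\Pi_f^K .
$$
Here $\Pi$ runs, with multiplicity, over the discrete automorphic representations with the infinitesimal character $\rho$ of the trivial representation. Such a form has automorphic forms as its \emph{coefficients}.

\begin{pro}\label{L2}
The map $\mathcal H^i(X_K)\to H^i(X_K)$ has image $h^i(X_K)$ and preserves Hodge types. If $i\leq n-1$ it is injective, and the formula
$$
\langle a,b\rangle=\int_{X_K}a\wedge b\wedge L^{n-i}
$$
on harmonic representatives defines a perfect pairing of motives on $h^i(X_K)$, with values in $\Qb(-i)$.
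\end{pro}

\begin{proof}
By \cite{Lo}, \cite{SS}, the $L^2$ complex is the intersection complex of $X_K^*$. Thus $\mathcal H^i(X_K)=IH^i(X_K^*)$. This respects $L$ and the duality pairings, since a pairing of intersection complexes is determined on the open stratum. The first assertion is \cite{HZ} Thm. 5.4. The boundary of $X_K^*$ has codimension at least $n-1$, which gives injectivity for $i\leq n-1$.

By \cite{CM}, $IH^*(X_K^*)$ is a subquotient motive of $H^*(\overline X_K)$. Its pairing, the operator $L$ and the map to $H^*(X_K)$ are induced from $\overline X_K$. The pairing is perfect by hard Lefschetz.
\end{proof}

For $i\leq n-1$ the primitive part of $h^i$ is the orthogonal of $Lh^{i-2}$. So the Lefschetz decomposition is a decomposition of motives. Recall also that a closed rapidly decreasing form defines a compactly supported class \cite{Bo}. Its integral against a closed form of moderate growth depends only on the class of the latter.

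\subsection{The archimedean components}

Let $Q$ and $P$ be the stabilizers in $G(\R)$ of an isotropic line and of an isotropic plane $\Lambda$ containing it. Their Levi factors are $\GL(1)\times\SO(n-1,1)$ and $\GL(\Lambda)\times\SO(n-2)$. Their modulus characters are $\delta_Q=|a|^n$ and $\delta_P=|\det|^{n-1}$.

Let $D_k$ be the discrete series of $\GL(2,\R)$ of weight $k\geq2$, trivial on positive scalars. For an irreducible representation $\tau$ of $\SO(n-2)$ put
$$
I(k,\tau,s)=\Ind_P^{G(\R)}(D_k|\det|^s\otimes\tau).
$$
Induction is smooth and normalized.

\begin{pro}\label{VZ}
Let $p>q\geq0$. An irreducible unitary representation of $G(\R)$ with a primitive class of type $(p,q)$ exists if and only if $p\geq n/2$ and $p+q\leq n$. It is unique if $p>n/2$. If $p=n/2$ there are two, conjugate under $\mathrm O(n,2)$, and $A^{p,q}$ denotes either. Put
$$
i=p+q,\qquad k=p-q+1,\qquad d=n+1-i,\qquad \nu=(d-1)/2 .
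$$
The primitive cohomology of $A^{p,q}$ consists of two lines, of types $(p,q)$ and $(q,p)$. Its lowest $K_\infty$-types occur in $\bigwedge^i\fp$.

If $d=1$, it is a discrete series. If $d\geq2$, it is the Langlands quotient of $I(k,\tau,\nu)$ and the Langlands submodule of $I(k,\tau,-\nu)$. Here $\tau$ has highest weight $(2^q,1^{d-2},0,\dots,0)$, up to the sign of the last coordinate.
\end{pro}

\begin{proof}
This makes explicit \cite{VZ} Thms. 5.6 and 6.16 and Prop. 6.19. The weights of $\fp^+$ are $e_0\pm e_j$, together with $e_0$ if $n$ is odd. In the Levi subgroup of a $\theta$-stable parabolic, the factor involving $e_0$ is therefore $\SO(m,2)$ or $\mathrm U(d-1,1)$. The first case gives only types $(r,r)$. In the second case the unitary factor occupies the segment
\begin{equation}\label{segment}
n/2-q,\ n/2-q-1,\ \dots,\ p-n/2
\end{equation}
of $\rho=(n/2,n/2-1,\dots)$. Its end points are $(k-1)/2\pm\nu$. For $d\geq2$, the other entries of $\rho$ form the infinitesimal character of $\tau$.
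\end{proof}

We keep this notation. We call $x$ an \emph{exponent along $Q$} of a Harish-Chandra module if $\delta_Q^{1/2}a^x$, for $a>0$, occurs in its coinvariants under the nilradical of $Q$. Exponents along $P$ are defined in the same way, using $\delta_P^{1/2}\det^x$ on positive scalars.

\begin{lem}\label{exp}
The exponents of $A^{p,q}$ are at least $0$ along $Q$, and at least $-\nu$ along $P$.
\end{lem}

\begin{proof}
They have the forms $x_1$ and $(x_1+x_2)/2$ respectively, where $(x_1,x_2)$ is an exponent along $P\cap Q$. For a discrete series both numbers are positive.

Let $d\geq2$ and $\kappa=(k-1)/2$. By \cite{HS} Thm. 3.6, the exponents of any subquotient of $I(k,\tau,\nu)$ occur in the expansion of its character in the negative chamber. By the induced character formula they belong to the list
$$
(\kappa+\epsilon\nu,-\kappa+\epsilon\nu),\qquad(\kappa+\epsilon\nu,\kappa-\epsilon\nu),\qquad\epsilon=\pm1,
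$$
up to adding sums of positive roots. Positive roots satisfy $x_1\geq0$ and $x_1+x_2\geq0$. It remains to note that $\kappa-\nu=p-n/2\geq0$.
\end{proof}

\begin{lem}\label{cochains}
Let $d\geq2$ and let $\tau$ be as in Prop. \ref{VZ}.
\begin{enumerate}
\item $\Hom_{K_\infty}(\bigwedge^j\fp,I(k,\tau,s))=0$ for all $s$ and all $j<i$.
\item For real $s>\nu$, the Langlands quotient of $I(k,\tau,s)$ is not unitary.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $U$ be the standard representation of $\SO(n-2)$. Under $\SO(2)\times\SO(n-2)\subset P\cap K_\infty$ we have
$$
\fp=\C_2\oplus\C_0^2\oplus\C_{-2}\oplus U_1\oplus U_{-1},
$$
where subscripts are weights of $\SO(2)$. By Frobenius reciprocity, a non-zero map gives a copy of $\tau$ in $\bigwedge^j\fp$ of weight at least $k$ in absolute value. By symmetry we may take the weight positive. Suppose this copy involves $\bigwedge^aU_1\otimes\bigwedge^bU_{-1}$ and $e\in\{0,1\}$ factors $\C_2$. Then $a-b+2e\geq k$. A weight with $q$ coordinates $\pm2$ can occur only if $b\geq q$. Hence
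$$
j\geq a+b+e\geq2q+k-e\geq i .
$$

(2) The lowest $K_\infty$-types of $I(k,\tau,s)$ do not depend on $s$, and they survive in the Langlands quotient for every $s>0$ (\cite{Kn} Thm. 15.10). Taking $s=\nu$ shows that they occur in $\bigwedge^i\fp$. So the Langlands quotient always has non-zero cochains. If it is unitary, Kuga's lemma (\cite{BW} II.2) shows that its Casimir eigenvalue is at most $0$. This eigenvalue is a positive multiple of $s^2-\nu^2$.
\end{proof}

\subsection{The boundary and residual classes}

In this subsection $V$ contains a rational isotropic plane $\Lambda$, with stabilizer $P$, and $U=\Lambda^\perp/\Lambda$. Fix $(p,q)$ and $\tau$ as in Prop. \ref{VZ}, with $i\leq n-1$. Let $\mathcal A(\tau)$ be the space of automorphic forms on the definite group $\SO(U)$ of type $\tau$ at infinity.

Rohlfs and Speh \cite{RS} showed that residual classes of lowest degree are detected on the boundary. See also \cite{Ma} for holomorphic forms. We need a motivic version.

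\begin{pro}\label{boundary}
Let $g$ be a newform of weight $k$. Suppose that $b\in h^i(X_K)$ has no isotypic component of type $M(g)(-q)$ or $M(\bar g)(-q)$. Then the constant term along $P$ of its harmonic representative has zero projection to $\pi_g\otimes\mathcal A(\tau)$.
\end{pro}

\begin{proof}
Let $D\subset\overline X_K$ be the part of the boundary lying over the open one-dimensional cusps. Over $\Q$, it is a disjoint union of finite quotients of $(n-2)$-fold fibre powers of universal elliptic curves over modular curves (\cite{Pi} Chapters 7 and 12). The space
$$
X_P=P(\Q)\backslash G(\A)/K_\infty K
$$
is a punctured disc bundle over $D$. The map $X_P\to X_K$ extends to a map from the disc bundle to $\overline X_K$, which is the inclusion of $D$ on the zero section.

The cohomology groups of $D$ and of $X_P$ are computed from those of modular curves with coefficients in algebraic representations of $\GL(\Lambda)$. Each has a $\pi_g$-part as a direct summand, and pullback from $D$ to $X_P$ commutes with the projections to these parts. By \cite{Sc}, the $\pi_g$-part of $H^i(D)$ is a sum of Tate twists of $M(g)$, or of $M(\bar g)$, according to conventions. It has weight $i=k-1+2q$, so the twist is $-q$.

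By semisimplicity, $b$ lifts to a class $\tilde b\in H^i(\overline X_K)$ with no component of either type. Then $\tilde b|_D$ has zero $\pi_g$-part. Hence so does the pullback of $b$ to $X_P$.

This pullback is represented by the constant term. The summand of $H^*(X_P)$ belonging to $\pi_g\otimes\mathcal A(\tau)$ is the $(\fg,K_\infty)$-cohomology of the $K$-fixed vectors in
$$
\Ind_{P(\A)}^{G(\A)}\big(C^\infty(\R_{>0})\otimes\pi_g\otimes\mathcal A(\tau)\big),
$$
where $\R_{>0}$ is central in $\GL(\Lambda)$; see \cite{Schw}. So the projected constant term is a coboundary in this complex. The module has the same $K_\infty$-types as $I(k,\tau,s)$. By Lem. \ref{cochains}(1) there are no cochains of degree $i-1$, and the projection vanishes.
\end{proof}

\begin{cor}\label{residual}
Assume that $\pi_g$ is self-dual, and let $\sigma\subset\mathcal A(\tau)$ be irreducible. Let $\omega\in\mathcal H^i(X_K)$ have as coefficients residues, at a point $s>0$, of Eisenstein series induced from $\pi_g|\det|^s\otimes\sigma$. Then the class of $\omega$ is $M(g)(-q)$-isotypic.
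\end{cor}

\begin{proof}
Let $b$ lie in the sum $B$ of the other isotypic components. Apply Prop. \ref{boundary} with $\tau^\vee$ in place of $\tau$. It shows that the coefficients of $b$ integrate to zero against all pseudo-Eisenstein series induced from $\pi_g\otimes\sigma$. This cuspidal datum is fixed by the non-trivial Weyl element, so the closed span of these series contains the residues \cite{MW}. Thus $\langle\omega,b\rangle=0$.

Since $g=\bar g$, the motive $M(g)(-q)$ is its own dual with values in $\Qb(-i)$. By Prop. \ref{L2}, the orthogonal of $B$ is the $M(g)(-q)$-isotypic component.
\end{proof}

\section{Zeta integrals}\label{zeta}

In this section $\Pi$ and $\pi=\pi_g$ satisfy the hypotheses of Thm. \ref{main1}. The numbers $i,k,d,\nu$ are those attached to $A=A^{p,q}$ and $G$. Note that $A\simeq A^\vee\simeq\overline A$, by uniqueness.

\subsection{The global integral}\label{global}

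As $\dim V\geq5$, we can write $V=\Lambda_1\oplus V_0\oplus\Lambda_1^*$ with $\Lambda_1$ an isotropic line and $V_0$ of signature $(n-1,1)$. Let $Q$ be the stabilizer of $\Lambda_1$. We identify its unipotent radical $N$ with $V_0$. Fix a non-trivial character $\psi$ of $\Q\backslash\A$. For $t\in V_0$ and $\varphi\in\Pi$ put
$$
\psi_t(x)=\psi((x,t)),\qquad \varphi_t(\gamma)=\int_{N(\Q)\backslash N(\A)}\varphi(x\gamma)\psi_t(x)\,dx .
$$

Suppose that $(t,t)<0$. Then $U=t^\perp\subset V_0$ is positive definite of dimension $n-1$. Put
$$
V'=V\oplus\Q e,\qquad (e,e)=-(t,t),\qquad G'=\SO(V').
$$
The space $V'$ has signature $(n+1,2)$. The plane $\Lambda=\Lambda_1\oplus\Q(e+t)$ is isotropic, and its stabilizer $P'$ has Levi factor $\GL(\Lambda)\times\SO(U)$.

The group $G$ has two orbits on $P'\backslash G'$. The closed orbit consists of the planes contained in $V$. The open orbit has stabilizer
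$$
H=G\cap P'=(\GL(1)\times\SO(U))N,
$$
which maps onto the mirabolic subgroup of $\GL(\Lambda)$. Put $R=\SO(U)N$.

Let $\sigma$ be an irreducible automorphic representation of $\SO(U)$. Let $F_s$ be a smooth holomorphic section of $\Ind_{P'(\A)}^{G'(\A)}(\pi|\det|^s\otimes\sigma)$. Its Eisenstein series $E(\gamma,F_s)$ is meromorphic in $s$ and continuous in the section \cite{La}. The poles at real $s>0$ are simple, with square integrable residues (\cite{MW} IV.3.11). Define
$$
\mathcal Z(s)=\int_{G(\Q)\backslash G(\A)}E(\gamma,F_s)\varphi(\gamma)\,d\gamma .
$$
Let $W_s$ be the Whittaker coefficient of $F_s$ along $\GL(\Lambda)$ that transforms by $\psi_t$ under $N$.

\begin{pro}[\cite{GPR}; see also \cite{JZ} section 4]\label{unfold}
Let $S$ be sufficiently large, and let $F_s$ and $\varphi$ be the standard unramified data outside $S$. For $\mathrm{Re}(s)$ large,
$$
\mathcal Z(s)=\mathcal Z_S(s)\,\frac{L^S(s+\frac12,\Pi\times\pi)}{L^S(s+1,\sigma\times\pi)\,L^S(2s+1,\pi,r)} .
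$$
Here $r=\bigwedge^2$ if $n$ is odd, $r=\mathrm{Sym}^2$ if $n$ is even, and
$$
\mathcal Z_S(s)=\int_{R(\Q_S)\backslash G(\Q_S)}\int_{\SO(U)(\Q)\backslash\SO(U)(\A)}W_s(h\gamma)\,\varphi_t(h\gamma)\,dh\,d\gamma .
$$
\end{pro}

This is the integral of Ginzburg, Piatetski-Shapiro and Rallis. For $n=3$ it is Furusawa's \cite{Fu}. We say that $\Pi$ has a \emph{$(t,\sigma)$-period} if some $\varphi_t$ pairs non-trivially with $\sigma$ over $\SO(U)(\Q)\backslash\SO(U)(\A)$.

\subsection{Archimedean computation}

Here the groups above are formed over $\R$, from any $t\in V_0(\R)$ with $(t,t)<0$. Since $p\geq(n+1)/2$, Prop. \ref{VZ} applies to $G'$ with the same $(p,q)$, and with $d+1$ in place of $d$. It gives a unitary representation $A'$ of $G'$. This is the Langlands quotient of
$$
I'=\Ind_{P'}^{G'}(D_k|\det|^{d/2}\otimes\tau),
$$
where from now on $\tau$ is a representation of $\SO(n-1)$ with highest weight $(2^q,1^{d-1},0,\dots,0)$, up to the sign of the last coordinate. Let $c'$ be a non-zero primitive cocycle of type $(p,q)$ with values in $A'$.

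The next result is a local Lefschetz property, of the kind studied by Harris and Li \cite{HL} and by Venkataramana \cite{Ve}.

\begin{pro}\label{SBO}
There is a bounded $G$-equivariant map $T:A'\to A$ such that $T\circ c'|_{\bigwedge^i\fp}$ has a non-zero class in $H^i(\fg,K_\infty;A)$.
\end{pro}

\begin{proof}
Let $u$ be a $(\fg,K_\infty)$-cochain of type $(p,q)$ with values in a unitary representation. Contracting coefficients by the inner product, define $\beta(u)\in\R$ by
$$
\varepsilon\,u\wedge\bar u\wedge L^{n-i}=\beta(u)L^n,\qquad\varepsilon=(\sqrt{-1})^{p-q}(-1)^{i(i-1)/2}.
$$
By the Hodge--Riemann relations, $\beta$ is positive on non-zero primitive cochains. It is non-positive on $L$ times a primitive cochain.

The form $\varepsilon\,c'\wedge\bar c'\wedge L^{n-i}$ is a $K'_\infty$-invariant form of degree $2n$ on $\fp'$, which has dimension $2n+2$. The invariant $2$-forms are the multiples of $L$, so this form equals $\lambda L^n$ for some $\lambda$. Multiplying by $L$ and using that $c'$ is primitive gives $\lambda>0$. Hence the restriction $c$ of $c'$ to $\bigwedge^i\fp$ satisfies $\beta(c)=\lambda>0$.

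Let $A'_0\subset A'$ be the kernel of the self-adjoint Casimir operator of $G$, and let $c_0$ be the projection of $c$ to $A'_0$. By Kuga's lemma, a cocycle is exact on any spectral subspace where the Casimir operator is bounded away from $0$. So $c-c_0$ is a limit of coboundaries. As $\beta$ vanishes on coboundaries, $\beta(c_0)=\beta(c)>0$.

Since $c'$ is primitive, $L^{n+2-i}c_0=0$. The Lefschetz decomposition of $c_0$ therefore has only two terms, $c_0=u_0+Lu_1$, with $u_0$ and $u_1$ primitive. The sign of $\beta(c_0)$ shows that $u_0\neq0$.

Decompose $A'_0$ as a direct integral of irreducible representations of $G$. Almost all have Casimir eigenvalue zero, so all their cochains are harmonic. Wherever the component of $u_0$ is non-zero, the representation is $A$, by Prop. \ref{VZ}. Thus $A$ occurs discretely. Take for $T$ the projection to a copy of $A$ in which $u_0$ has a non-zero component.
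\end{proof}

\begin{pro}\label{localB}
There is a non-zero continuous $R$-equivariant map $\lambda:A^\infty\to\tau^\vee\otimes\psi_t^{-1}$.
\end{pro}

\begin{proof}
Regard $T$ as a map $I'\to A$, and $I'$ as a space of sections over $P'\backslash G'$ with fibre $\mathcal E=D_k|\det|^{(d+n)/2}\otimes\tau$.

Suppose that $T$ kills all sections supported in the open orbit. By continuity it factors through jets of some finite order along the closed orbit $P\backslash G$. The conormal space is the standard representation $\mathrm{std}$ of $\GL(2)$, and $\delta_{P'}=\delta_P|\det|$ on $P$. So for some $m\geq0$ we obtain a non-zero map
$$
\Ind_P^G\big(D_k|\det|^{(d+1)/2}\otimes\mathrm{Sym}^m(\mathrm{std})\otimes\tau|_{\SO(n-2)}\big)\longrightarrow A .
$$
By duality and Frobenius reciprocity, $A$ has the exponent $-(d+1+m)/2$ along $P$. This is less than $-\nu$, contrary to Lem. \ref{exp}.

Thus $T$ is non-zero on the compact induction of $\mathcal E$ from $H$ to $G$. Frobenius reciprocity gives a non-zero continuous bilinear form $\mathcal B$ on $\mathcal E\times A^\infty$ with
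$$
\mathcal B(hu,hv)=\delta_Q(h)\mathcal B(u,v),\qquad h\in H .
$$
Realize $D_k$ in its Kirillov model. On each half-line its vectors are $|y|^{k/2}$ times a Schwartz function on the closed half-line. The group $\GL(1)$ acts by dilation, and $x\in N$ acts by multiplication by $\psi_t(yx)$.

Suppose that $\mathcal B$ kills $C_c^\infty(\R^\times)\otimes\tau$. By continuity it depends on finitely many terms of the expansion at $y=0$. Let $|y|^{k/2+m}$ be the last term on which it depends. Modulo later terms, $N$ acts trivially on this term, and $a>0$ acts in $\mathcal E$ by $a^{m+(k+d+n)/2}$. Hence $A$ has the exponent $-m-(k+d)/2$ along $Q$. This again contradicts Lem. \ref{exp}.

So $\mathcal B$ is non-zero on $C_c^\infty(\R^\times)\otimes\tau$, which is the compact induction of $\tau\otimes\psi_t$ from $R$ to $H$. A second use of Frobenius reciprocity gives $\lambda$.
\end{proof}

\subsection{Bessel periods and the residue}

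We pass from local to global Fourier coefficients by a method that goes back to Howe \cite{Ho}.

\begin{pro}\label{globalB}
There are $t\in V_0$ with $(t,t)<0$, and $\sigma$ with $\sigma_\infty\simeq\tau$, such that $\Pi$ has a $(t,\sigma)$-period.
\end{pro}

\begin{proof}
Take $t_0\in V_0(\R)$ and $\lambda$ as in Prop. \ref{localB}. Let $C$ be the component of $\{(t,t)<0\}$ containing $t_0$. The identity component $M$ of the Levi factor of $Q(\R)$ permutes the characters $\psi_t$, $t\in C$, transitively. The stabilizer $M_t$ of $\psi_t$ is the compact group $\SO(t^\perp)$. Choose $m_t\in M$, smooth in $t$, carrying $\psi_{t_0}$ to $\psi_t$, with $m_{t_0}=1$. We use $m_t$ to identify $M_t$ with $M_{t_0}$.

Let $\xi\in C_c^\infty(M)$ be the convolution of the idempotent of $M_{t_0}$ for $\tau^\vee$ with an approximate identity. Then $\xi v$ is always $\tau^\vee$-isotypic, and we can arrange that $\lambda\circ\xi\neq0$. Choose $\chi\in C_c^\infty(C)$ with $\chi(t_0)=1$, and define a function $\phi$ on $N(\R)\times M$ by
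$$
\int_{N(\R)}\phi(x,m)\psi_t(x)^{-1}dx=\chi(t)\,\xi(m_t^{-1}m).
$$
The right side is read as zero outside $C$. The function $\phi$ is Schwartz in $x$ and compactly supported in $m$. So $\Phi v=\iint\phi(x,m)\,xmv\,dx\,dm$ converges in $A^\infty$. For any continuous functional $\mu$ that transforms by $\psi_t^{-1}$ under $N(\R)$,
\begin{equation}\label{cut}
\mu(\Phi v)=\chi(t)\,\mu(m_t\,\xi v).
\end{equation}
Taking $\mu=\lambda$ shows that $\Phi\neq0$.

Choose $\varphi\in\Pi$ with $\Phi\varphi\neq0$. By real approximation, $\Phi\varphi$ is non-zero at a point of $G(\A_f)$. After translating we may assume that $\Phi\varphi(1)\neq0$. Then $(\Phi\varphi)_t(1)\neq0$ for some rational $t$. By \eqref{cut}, $t$ lies in $C$, and $\varphi'=m_t\,\xi\varphi$ satisfies $\varphi'_t(1)\neq0$. The restriction of $\varphi'_t$ to $\SO(U)(\A)$ is thus non-zero and of type $\tau^\vee$ at infinity. It pairs non-trivially with some $\sigma$ of type $\tau$.
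\end{proof}

Fix such $t$ and $\sigma$, and form $G'$ as in section \ref{global}. The use of a pole to obtain a period of a residual representation follows Ginzburg, Jiang and Rallis \cite{GJR}.

\begin{pro}\label{period}
There are $F_s$ and $\varphi\in\Pi$ such that
$$
\int_{G(\Q)\backslash G(\A)}\big(\mathrm{Res}_{s=d/2}E(\gamma,F_s)\big)\varphi(\gamma)\,d\gamma\neq0 .
$$
At the real place, the residue map factors through $I'\to A'$.
\end{pro}

\begin{proof}
A residue is determined by its constant term, which is the residue of the standard intertwining operator. Since $D_k\otimes\tau$ is tempered, the archimedean operator converges for $s>0$, and its image is the Langlands quotient. This proves the last assertion. Residues are square integrable, so Lem. \ref{cochains}(2) for $G'$ also shows that $E$ has no pole at real $s>d/2$.

The intertwining operator is therefore holomorphic at these points. Its unramified factor is
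$$
\frac{L^S(s,\sigma\times\pi)\,L^S(2s,\pi,r)}{L^S(s+1,\sigma\times\pi)\,L^S(2s+1,\pi,r)} .
$$
At places in $S$, sections supported in the open Bruhat cell make the local factors non-zero. So this quotient is holomorphic at real $s>d/2$. For real $s\geq d/2+1$, the factors involving $r$ are finite and non-zero. Hence a pole of $L^S(s,\sigma\times\pi)$ at such a point forces a pole at $s+1$. The Euler product converges for large $s$, so there is no pole at $d/2+1$.

Next choose $F_s$ at the places of $S$. Take it supported in the open orbit, with compactly supported Kirillov functions. Then $\mathcal Z_S(s)$ is an integral over a compact set, and is entire. In this way $W_{d/2}$ can be any smooth compactly supported section of $\sigma_S\otimes\psi_t$ over $R(\Q_S)\backslash G(\Q_S)$. As $\Pi$ has a $(t,\sigma)$-period, we can arrange that $\mathcal Z_S(d/2)\neq0$ when $S$ is large.

By hypothesis, $L^S(s+\frac12,\Pi\times\pi)$ has a pole at $s=d/2$. The denominator in Prop. \ref{unfold} has no pole there. So $\mathcal Z(s)$ has a pole at $d/2$. It is simple, and its residue is the stated integral.
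\end{proof}

\section{Proof of the main results}\label{proofs}

\begin{thm}\label{key}
Under the hypotheses of Thm. \ref{main1}, there are a level $K$, an $M(g)(-q)$-isotypic class $\omega\in h^i(X_K)$, and a harmonic form $\alpha$ of type $(q,p)$ with coefficients in $\Pi$, such that
$$
\int_{X_K}\omega\wedge\alpha\wedge L^{n-i}\neq0 .
$$
\end{thm}

\begin{proof}
By Prop. \ref{period}, we can fix finite components $F_f$ and $\varphi_f$ for which the period is a non-zero continuous $G(\R)$-invariant bilinear form on $(A')^\infty\times A^\infty$. Such a form is unique up to a scalar (\cite{SZ} Thm. B). So it is a non-zero multiple of the form defined by the map $T$ of Prop. \ref{SBO} and the isomorphism $A\simeq A^\vee$.

Apply the residue map to $c'\otimes F_f$. This gives a square integrable harmonic form $\omega'$ on a Shimura variety $X'_{K'}$ of $G'$. Its degree satisfies $i\leq n=\dim X'_{K'}-1$. By Cor. \ref{residual} for $V'$, its class is $M(g)(-q)$-isotypic.

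Take $K\subset K'$ fixing $\varphi_f$, and let $\omega$ be the pullback of $\omega'$ under $X_K\to X'_{K'}$. This morphism is defined over $\Q$, so $\omega$ is $M(g)(-q)$-isotypic too.

The cocycle $T\circ c'|_{\bigwedge^i\fp}$ is non-zero and primitive of type $(p,q)$. By the Hodge--Riemann relations, its product with $L^{n-i}$ pairs non-trivially with a cocycle $c''$ of type $(q,p)$ in $A$. Put $\alpha=c''\otimes\varphi_f$. The integral in the statement is a non-zero multiple of this pairing.
\end{proof}

\begin{proof}[Proof of Thm. \ref{main1}]
The complex conjugate $\overline\Pi$ satisfies the same hypotheses, so we apply Thm. \ref{key} to it. The Hecke module $h^i(X)$ is semisimple by Prop. \ref{L2}. Pairing with forms in $\overline\Pi\simeq\Pi^\vee$ factors through its $\Pi_f$-isotypic part. Hence $\omega$ has a non-zero component in that part. Hecke operators are morphisms of motives, so this component is still $M(g)(-q)$-isotypic. Thus $M(g)(-q)$ occurs in $M(\Pi_f)$, and it is a direct summand by semisimplicity.
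\end{proof}

\begin{proof}[Proof of Cor. \ref{cor2}]
Here $i=n=3$. Take $g=g_4$ if $(p,q)=(3,0)$, and $g=g_2$ if $(p,q)=(2,1)$. Then
$$
L^S(s,\Pi\times\pi_g)=L^S(s,\pi_{g_4}\times\pi_g)\,L^S(s,\pi_{g_2}\times\pi_g).
$$
At $s=1$ one factor has a pole \cite{JS} and the other does not vanish \cite{Sh}. So Thm. \ref{main1} applies. Finally, $M(\Pi_f)$ has rank two by \cite{We} Thms. 1.1 and 5.2.
\end{proof}

We now state what we need from Arthur's classification.

\smallskip
\noindent\textbf{(A)} \emph{Let $\Pi$ be a cuspidal representation of $G(\A)$ with infinitesimal character $\rho$. There are self-dual unitary cuspidal representations $\pi_j$ of $\GL(r_j,\A)$ and integers $d_j\geq1$, with $\sum r_jd_j=2\lfloor n/2\rfloor+2$, such that the parameter $\boxplus_j\pi_j[d_j]$ gives the Satake parameters of $\Pi$ at almost all primes. Up to conjugation by $\mathrm O(n,2)$, the representation $\Pi_\infty$ lies in the Adams--Johnson packet of this parameter.}
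\smallskip

The members of that packet are Vogan--Zuckerman modules. Their Levi subgroups have a special orthogonal factor, and one unitary factor of rank $d_j$ for each constituent $D_m$ of each $\pi_{j,\infty}$. This unitary factor occupies the segment of $\rho$ of length $d_j$ centred at $(m-1)/2$.

Let $B^i(X_K)$ be the sum of the isotypic components of $h^i(X_K)$ that are not modular. It is preserved by Hecke operators, by pullback, by $L$, and by conjugation of the coefficients. For $i\leq n-1$ it is orthogonal to the modular part under $\langle\ ,\ \rangle$.

\begin{pro}\label{B}
Let $i\leq n-1$, and let $b\in B^i(X_K)$ be primitive of type $(q,p)$ with $p>q$.
\begin{enumerate}
\item The harmonic representative of $b$ is cuspidal.
\item Assume (A). If $p>n/2$ and $3(n+1-i)>2\lfloor n/2\rfloor+2$, then $b=0$.
\end{enumerate}
\end{pro}

\begin{proof}
(1) At infinity, the coefficients of $b$ generate a sum of representations $A^{p,q}$. The cuspidal exponents of a square integrable form are strictly negative (\cite{MW} I.4.11). By Lem. \ref{exp}, the constant term along $Q$ vanishes. If $V$ has no rational isotropic plane, this proves (1).

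Otherwise, the constant term along $P$ is cuspidal on the Levi factor. If it is non-zero, one of its components gives an embedding
$$
A^{p,q}\hookrightarrow\Ind_P^{G(\R)}(\pi'_\infty|\det|^{-s}\otimes\sigma'_\infty),\qquad\mathrm{Re}(s)>0,
$$
with $\pi'$ unitary, cuspidal and trivial on positive scalars. Comparing infinitesimal characters shows that $s$ is real and that $\pi'_\infty$ has regular integral infinitesimal character. Being unitary and generic, $\pi'_\infty$ is a discrete series. By uniqueness of Langlands data, $\pi'_\infty=D_k$ and $\sigma'_\infty$ is the representation $\tau$ of Prop. \ref{VZ}. Prop. \ref{boundary} says that this component is zero.

(2) Suppose that $b\neq0$. Choose an irreducible $G(\A_f)$-submodule of the primitive $(q,p)$-part of $\varinjlim_KB^i(X_K)$. It consists of all the harmonic $(q,p)$-forms with coefficients in one irreducible $\Pi$ with $\Pi_\infty\simeq A^{p,q}$. By (1), $\Pi$ is cuspidal.

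Since $d=n+1-i\geq2$, the Levi factor $\mathrm U(d-1,1)$ is non-compact. This factor and its segment \eqref{segment} are determined by $A^{p,q}$. By (A), there is an index $j_0$ such that $d_{j_0}=d$ and $\pi_{j_0,\infty}$ has the constituent $D_k$. As $\sum r_jd_j<3d$, we get $r_{j_0}=2$, and $d_j<d$ for $j\neq j_0$. So $\pi_{j_0}=\pi_g$ for a self-dual newform $g$ of weight $k$. We have
$$
L^S(s,\Pi\times\pi_g)=\prod_j\prod_{a=0}^{d_j-1}L^S\Big(s-\frac{d_j-1}{2}+a,\ \pi_j\times\pi_g\Big).
$$
At $s=(d+1)/2$, the factor with $j=j_0$ and $a=0$ has a pole. Every other factor is evaluated to the right of $1$, where it is finite and non-zero \cite{JS}. Thm. \ref{key} now gives a modular class that is not orthogonal to $B^i$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Thm. \ref{main2}]
By duality we may assume that $3i<2n$. We first show that $B^i(X_K)$ has no class of type $(q,p)$ with $p>q$.

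Suppose that $b\neq0$ is such a class. After lowering $i$, we may assume that it is primitive. We have $i\leq n-1$ and $3(n+1-i)\geq n+4$. By Props. \ref{VZ} and \ref{B}, $n$ is even, $p=n/2$, and $b$ is cuspidal. Moreover $\int b\wedge\bar b\wedge L^{n-i}\neq0$.

The class $L\in H^2(X_K)$ is a combination of special divisors (\cite{BLMM} section 8). Hence $b$ has a non-zero pullback $b_1$ to a Hecke translate $Y$ of the Shimura variety of some hyperplane of signature $(n-1,2)$. This class lies in $B^i(Y)$. As $n\geq4$, we have $i\leq n-2=\dim Y-1$. The class $b_1$ is primitive by Prop. \ref{VZ}, since $p-1<(n-1)/2$. Finally $p>(n-1)/2$ and
$$
3(n-i)>n=2\lfloor(n-1)/2\rfloor+2 .
$$
Prop. \ref{B}(2) for $Y$ gives $b_1=0$, a contradiction.

The space $B^i(X_K)$ comes from a rational Hodge substructure. We conclude that it is zero for odd $i$, and spanned by rational classes of type $(r,r)$ for $i=2r$. For $r<(n+1)/3$, every such class is a combination of special cycles, by the main theorem of \cite{BLMM} for $\SO(n,2)$. Hence $B^i(X_K)$ is an Artin--Tate motive. This proves the assertion for $h^i(X_K)$.

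It remains to treat the kernel of $H^i(\overline X_K)\to h^i(X_K)$. Up to duality and twist, its simple constituents occur in the weight graded pieces of the compactly supported cohomology of the boundary strata. These strata are tori over number fields and the variety $D$ of Prop. \ref{boundary}. All such pieces are sums of Artin--Tate and modular motives. Semisimplicity completes the proof.
\end{proof}

\begin{proof}[Proof of Cor. \ref{cor1}]
By the K\"unneth formula and duality, we must show that Galois equivariant maps between certain Tate twists of motives are spanned by morphisms of motives. All cohomological degrees involved are at most $2c<2n/3$.

The simple Artin--Tate motives and the motives $M(g)(j)$ have absolutely irreducible $\ell$-adic realizations \cite{Ri}. These are pairwise non-isomorphic, by Hodge--Tate weights and strong multiplicity one. With Thm. \ref{main2}, this settles every K\"unneth component except those involving $H^1$ of a curve $Z$.

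An Artin--Tate motive has even weight, so its realization does not map to $H^1(Z)$. If the realization of $M(g)(j)$ maps non-trivially to $H^1(Z)$, then Hodge--Tate weights show that $g$ has weight two and $j=0$. In that case $M(g)$ is a summand of $H^1$ of a modular curve, and Faltings' theorem \cite{Fa} applies.
\end{proof}

\begin{thebibliography}{BLMM17}

\bibitem[An96]{An} Y. Andr\'e, {\it Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES 83, (1996), 5-49.

\bibitem[Ar13]{Ar} J. Arthur, {\it The endoscopic classification of representations}, AMS Colloquium Publ. 61, (2013).

\bibitem[BLMM17]{BLMM} N. Bergeron, Z. Li, J. Millson, C. Moeglin, {\it The Noether-Lefschetz conjecture and generalizations}, Invent. Math. 208, (2017), 501-552.

\bibitem[Bo81]{Bo} A. Borel, {\it Stable real cohomology of arithmetic groups II}, Manifolds and Lie groups, Birkh\"auser, (1981), 21-55.

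\bibitem[BW00]{BW} A. Borel, N. Wallach, {\it Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., (2000).

\bibitem[CM15]{CM} M. de Cataldo, L. Migliorini, {\it The projectors of the decomposition theorem are motivated}, Math. Res. Lett. 22, (2015); arXiv:1401.3705.

\bibitem[Fa83]{Fa} G. Faltings, {\it Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73, (1983), 349-366.

\bibitem[Fu93]{Fu} M. Furusawa, {\it On $L$-functions for $\mathrm{GSp}(4)\times\GL(2)$ and their special values}, J. reine angew. Math. 438, (1993), 187-218.

\bibitem[GJR04]{GJR} D. Ginzburg, D. Jiang, S. Rallis, {\it On the nonvanishing of the central value of the Rankin-Selberg $L$-functions}, J. Amer. Math. Soc. 17, (2004), 679-722.

\bibitem[GPR97]{GPR} D. Ginzburg, I. Piatetski-Shapiro, S. Rallis, {\it $L$ functions for the orthogonal group}, Mem. Amer. Math. Soc. 128, no. 611, (1997).

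\bibitem[HD26]{HD} C. Halleck-Dub\'e, {\it The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

\bibitem[HL98]{HL} M. Harris, J.-S. Li, {\it A Lefschetz property for subvarieties of Shimura varieties}, J. Algebraic Geom. 7, (1998), 77-122.

\bibitem[HZ01]{HZ} M. Harris, S. Zucker, {\it Boundary cohomology of Shimura varieties III}, M\'em. Soc. Math. Fr. 85, (2001).

\bibitem[HS83]{HS} H. Hecht, W. Schmid, {\it Characters, asymptotics and $\mathfrak n$-homology of Harish-Chandra modules}, Acta Math. 151, (1983), 49-151.

\bibitem[HM26]{HM} S. Horinaga, S. Ma, {\it Holomorphic differential forms on some orthogonal modular varieties}, arXiv:2606.31395.

\bibitem[Ho81]{Ho} R. Howe, {\it Automorphic forms of low rank}, Lecture Notes in Math. 880, Springer, (1981), 211-248.

\bibitem[IP23]{IP} A. Ichino, K. Prasanna, {\it Hodge classes and the Jacquet-Langlands correspondence}, Forum Math. Pi 11, (2023); arXiv:1806.10563.

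\bibitem[JS81]{JS} H. Jacquet, J. Shalika, {\it On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. 103, (1981), 499-558, 777-815.

\bibitem[JZ20]{JZ} D. Jiang, L. Zhang, {\it Arthur parameters and cuspidal automorphic modules of classical groups}, Ann. of Math. 191, (2020), 739-827.

\bibitem[Kn86]{Kn} A. Knapp, {\it Representation theory of semisimple groups}, Princeton Univ. Press, (1986).

\bibitem[La08]{La} E. Lapid, {\it A remark on Eisenstein series}, Eisenstein series and applications, Progr. Math. 258, (2008), 239-249.

\bibitem[Le17]{Le} F. Lemma, {\it Algebraic cycles and residues of degree eight $L$-functions of $\mathrm{GSp}(4)\times\GL(2)$}, arXiv preprint, (2017).

\bibitem[Lo88]{Lo} E. Looijenga, {\it $L^2$-cohomology of locally symmetric varieties}, Compositio Math. 67, (1988), 3-20.

\bibitem[Ma24]{Ma} S. Ma, {\it Siegel operators for holomorphic differential forms}, arXiv:2409.04315.

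\bibitem[MW95]{MW} C. Moeglin, J.-L. Waldspurger, {\it Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, (1995).

\bibitem[P90]{Pi} R. Pink, {\it Arithmetical compactification of mixed Shimura varieties}, Bonner Math. Schriften 209, (1990).

\bibitem[Ri77]{Ri} K. Ribet, {\it Galois representations attached to eigenforms with Nebentypus}, Lecture Notes in Math. 601, Springer, (1977), 17-51.

\bibitem[RS11]{RS} J. Rohlfs, B. Speh, {\it Pseudo Eisenstein forms and the cohomology of arithmetic groups III: residual cohomology classes}, On certain $L$-functions, Clay Math. Proc. 13, (2011).

\bibitem[SS90]{SS} L. Saper, M. Stern, {\it $L_2$-cohomology of arithmetic varieties}, Ann. of Math. 132, (1990), 1-69.

\bibitem[Sc90]{Sc} A. Scholl, {\it Motives for modular forms}, Invent. Math. 100, (1990), 419-430.

\bibitem[Sch83]{Schw} J. Schwermer, {\it Kohomologie arithmetisch definierter Gruppen und Eisensteinreihen}, Lecture Notes in Math. 988, Springer, (1983).

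\bibitem[Sh81]{Sh} F. Shahidi, {\it On certain $L$-functions}, Amer. J. Math. 103, (1981), 297-355.

\bibitem[SZ12]{SZ} B. Sun, C.-B. Zhu, {\it Multiplicity one theorems: the Archimedean case}, Ann. of Math. 175, (2012), 23-44.

\bibitem[Sw22]{Sw} N. Sweeting, {\it Tate classes and endoscopy for $\mathrm{GSp}_4$ over totally real fields}, arXiv:2211.10838.

\bibitem[Ta19]{Ta} O. Ta\"ibi, {\it Arthur's multiplicity formula for certain inner forms of special orthogonal and symplectic groups}, J. Eur. Math. Soc. 21, (2019), 839-871.

\bibitem[Ve01]{Ve} T. N. Venkataramana, {\it Cohomology of compact locally symmetric spaces}, Compositio Math. 125, (2001), 221-253.

\bibitem[VZ84]{VZ} D. Vogan, G. Zuckerman, {\it Unitary representations with non-zero cohomology}, Compositio Math. 53, (1984), 51-90.

\bibitem[We09]{We} R. Weissauer, {\it Endoscopy for $\mathrm{GSp}(4)$ and the cohomology of Siegel modular threefolds}, Lecture Notes in Math. 1968, Springer, (2009).

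\end{thebibliography}
\end{document}
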